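\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Rectifiability via perforated tangents]{Characterising Rectifiable Metric Spaces via Perforated Tangent Spaces}
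\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a subset of a complete metric space with finite $\cH^n$ measure and positive lower density is $n$-rectifiable if and only if, at almost every point, some tangent space has topological dimension $n$ and no tangent space is perforated, that is, flat at infinity but with a hole. In particular, it suffices that each tangent \emph{contains} a quasisymmetric copy of $\R^n$. A closed topological copy suffices exactly when $n=1$.
\end{abstract}
\maketitle

\section{Introduction}

A subset $E$ of a metric space is \emph{$n$-rectifiable} when countably many Lipschitz images of subsets of $\R^n$ cover $\cH^n$-almost all of it. It is \emph{purely $n$-unrectifiable} when it meets every such image in an $\cH^n$-null set. We ask how little one needs to know about the tangent spaces of $E$ in order to conclude that $E$ is rectifiable.

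Suppose that $\cH^n(E)<\infty$ and that $E$ has positive lower density almost everywhere. In Euclidean space, Marstrand \cite{marstrand} and Mattila \cite{mattila} showed that $E$ is rectifiable if all of its tangents are $n$-planes. Bate \cite{bate} proved that, in any complete metric space, it is enough that they are uniformly bi-Lipschitz to $\R^n$. For $n=1$, Bate and Valentine \cite{bv} weakened this to connectedness. Each of these hypotheses constrains the whole of every tangent. We show that, in every dimension, it is enough that one tangent is $n$-dimensional and that one particular kind of tangent does not occur.

Let $(Y,\rho,y)$ be a proper pointed metric space. We call a Lipschitz map $g\colon Y\to\R^n$ a \emph{chart at infinity} if there are norms $\|\cdot\|_R$ on $\R^n$, equivalent to a fixed norm uniformly in $R$, such that, as $R\to\infty$,
\begin{equation}\label{chart}
\begin{gathered}
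\sup_{a,b\in B(y,R)}\big|\rho(a,b)-\|g(a)-g(b)\|_R\big|=o(R),\\
\sup_{|z|\le R}\dist(z,g(Y))=o(R).
\end{gathered}
\end{equation}
Thus every blow-down of $Y$ is an $n$-dimensional normed space. We call $Y$ \emph{perforated} if it has a chart at infinity that is not surjective. The model is $\R^n$ with an open cube removed. We call $Y$ \emph{$(n-1)$-acyclic} if its reduced \v Cech cohomology, with coefficients in a fixed field, vanishes in degrees $0,\dots,n-1$. Below, a tangent at $x$ is the support of an element of $\Tan(\cH^n\llcorner E,x)$, as in \cite{bate,bv}; see \S\ref{prelims}.

\begin{theorem}\label{main}
Let $X$ be a complete metric space, $n\ge1$, and let $E\subset X$ be $\cH^n$-measurable with $\cH^n(E)<\infty$. The following are equivalent:
\begin{enumerate}
\item $E$ is $n$-rectifiable.
\item For $\cH^n$-a.e.\ $x\in E$, $\Theta^n_*(E,x)>0$, some tangent at $x$ has topological dimension at least $n$, and no tangent at $x$ is perforated.
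\item For $\cH^n$-a.e.\ $x\in E$, $\Theta^n_*(E,x)>0$ and every tangent at $x$ contains a quasisymmetric copy of $\R^n$.
\item For $\cH^n$-a.e.\ $x\in E$, $\Theta^n_*(E,x)>0$, some tangent at $x$ has topological dimension at least $n$, and every tangent at $x$ is $(n-1)$-acyclic.
\end{enumerate}
If $n=1$, they are also equivalent to:
\begin{enumerate}[resume]
\item For $\cH^1$-a.e.\ $x\in E$, $\Theta^1_*(E,x)>0$ and every tangent at $x$ is connected or contains a closed subset homeomorphic to $\R$.
\end{enumerate}
\end{theorem}

The other conditions follow easily from (1) by the work of Kirchheim \cite{kirchheim}, so the content of the theorem is their sufficiency. For $n=1$, condition (4) is the hypothesis of \cite{bv}, and (2) and (5) weaken it. Condition (3) weakens the hypothesis of \cite{bate}. The copy of $\R^n$ need not pass through the base point or have uniform constants, and the rest of the tangent is arbitrary.

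We also remove the upper density bound that is implicit in $\cH^n(E)<\infty$. A measure is \emph{$n$-rectifiable} if it is absolutely continuous with respect to $\cH^n$ and concentrated on an $n$-rectifiable set. We write $\Tan_n(\mu,x)$ for the set of limits of $(X,d/r,r^{-n}\mu,x)$ as $r\to0$.

\begin{theorem}\label{measures}
Let $\mu$ be a finite Borel measure on a complete separable metric space and let $S$ be a Borel set. Suppose that, for $\mu$-a.e.\ $x\in S$, $\Theta^n_*(\mu,x)>0$, some element of $\Tan_n(\mu,x)$ has topological dimension at least $n$, and no element of $\Tan_n(\mu,x)$ is perforated. Then $\mu\llcorner S$ is $n$-rectifiable.
\end{theorem}

Positive lower density cannot be dropped, by an example of Preiss \cite[5.8--5.9]{preiss}. Nor can the condition on topological dimension, as is shown by the four corner Cantor set for $n=1$ and by $([0,1],|\cdot|^{1/n})$ for $n\ge2$. The following examples address the other hypotheses.

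\begin{theorem}\label{examples}
There are compact, Ahlfors $n$-regular, purely $n$-unrectifiable metric spaces with the following properties at almost every point.
\begin{enumerate}[label=(\alph*)]
\item For $n\ge1$: every tangent is isometric to $\ell^n_\infty\setminus H$, where $H$ is a product of open intervals, possibly empty or unbounded.
\item For $n\ge2$: every tangent contains a closed subset homeomorphic to $\R^n$.
\end{enumerate}
\end{theorem}

By (a), tangents with a single hole cannot be allowed in (2), a half-space cannot replace $\R^n$ in (3), and $n-2$ cannot replace $n-1$ in (4). For $n=1$, (a) also shows that it is not enough for all components of all tangents to be unbounded. By (b), the copy of $\R^n$ in (3) can be taken to be merely closed and topological only when $n=1$.

The argument of \cite{bv} finds gaps in a purely unrectifiable set and observes that a connected tangent must cross them. Since our tangents may be disconnected, we compare masses instead. Among all pieces of tangents that a $1$-Lipschitz map wraps essentially over a cube, let $w$ be the least ratio of mass to volume. A piece whose ratio is close to $w$ has no mass to spare, and so cannot fall into two distant parts. This yields a map from a small ball of $X$ to $\R^n$ that looks bi-Lipschitz and has density close to $w$. We subdivide the target until one of these two features is lost, which happens almost everywhere if $E$ is purely unrectifiable. The blow-up at a typical stopping cube has a chart at infinity. If it is not perforated, its density is at least $w$ everywhere, so the stopping was caused by an excess of mass. There is then no deficit to balance these excesses, which is a contradiction. This uses neither Alberti representations nor the perturbation theorem of \cite{perturb}, on which \cite{bate} relies.

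We next mention related work and the sources of some ideas. In Euclidean space, David and Semmes \cite[Chapter II.3]{ds93} obtained uniform rectifiability from a quantitative relative of (3) involving affine planes. David and Le Donne \cite{dl} found a rectifiable piece in compact spaces of topological dimension $n$, finite $\cH^n$ measure and positive lower density. David and Kleiner \cite{dk} treated planar blow-ups in the presence of two Alberti representations. Corollary \ref{doubling} should be compared with the theorem of Azzam and Mourgoglou \cite{am} on doubling measures with connected support. Blowing up a Lipschitz map at a nearly extremal cube is a device of David and Semmes \cite[Chapter 12]{ds97}, and our stopping time is in the tradition of David \cite{david}. Improving a topological property of all tangents to a quantitative one by compactness, as in Proposition \ref{acyclic}, follows \cite{bv,dk}.

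In \S\ref{prelims} we collect what we need on tangents and essential maps. In \S\ref{perf} we give conditions that rule out perforation, and in \S\ref{sheets} we study the least density $w$. The stopping time argument and the proofs of Theorems \ref{main} and \ref{measures} are in \S\ref{results}. The examples are constructed in \S\ref{carpets}.

\section{Preliminaries}\label{prelims}

Balls $B(x,r)$ are closed. We give $\R^n$ the maximum norm $|\cdot|$, so that $\R^n$-valued Lipschitz maps extend with the same constant. For $A\subset\R^n$ we write $|A|=\cL^n(A)$. Cubes have sides parallel to the axes and are closed, except that dyadic cubes are half-open. A cube $Q$ has side $\ell(Q)$, its concentric dilates are $\lambda Q$, and $Q(z,r)$ is the cube with centre $z$ and side $2r$.

\subsection{General measure theory}
Measures are Borel measures on complete separable metric spaces and are finite on bounded sets. Sets of finite $\cH^n$ measure are separable, so this is no restriction in Theorem \ref{main}. The densities $\Theta^n_*(\mu,x)$ and $\Theta^{*n}(\mu,x)$ are the lower and upper limits of $\mu(B(x,r))/(2r)^n$ as $r\to0$, and $\Theta^n_*(E,x)$ refers to $\mu=\cH^n\llcorner E$. If $\cH^n(E)<\infty$, the upper density of this measure is at most $1$ almost everywhere \cite[2.10.19]{federer}.

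Let $\mu$ be finite. A Borel set $P$ is \emph{pure} if $\mu(\Sigma)=0$ for every Borel $\Sigma\subset P$ such that $\mu\llcorner\Sigma$ is $n$-rectifiable. By exhaustion, every Borel set is the union of a pure set and a set on which $\mu$ is $n$-rectifiable.

\begin{lemma}\label{covering}
Let $\mu$ be finite and let $G$ be compact.
\begin{enumerate}
\item If $\mu(B(x,r))\ge cr^n$ for all $x\in G$ and $r\le r_0$, where $c,r_0>0$, then $\mu$-null subsets of $G$ are $\cH^n$-null.
\item For $\mu$-a.e.\ $x\in G$, $\mu(B(x,r)\setminus G)/\mu(B(x,5r))\to0$ as $r\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N\subset G$ and let $U\supset N$ be open. The $5r$-covering lemma gives disjoint balls $B_i=B(x_i,r_i)\subset U$, centred in $N$ and of arbitrarily small radii, such that the $5B_i$ cover $N$. In (1) we have $\sum r_i^n\le\mu(U)/c$. In (2), let $N$ be the set where the upper limit exceeds $t>0$, take $U\supset G$, and use only balls with $\mu(B_i\setminus G)>t\mu(5B_i)$. Then $N$ has outer measure at most $\mu(U\setminus G)/t$. Both claims follow by outer regularity.
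\end{proof}

\subsection{Tangents of metric measure spaces}
Pointed metric measure spaces $(X_j,d_j,\mu_j,x_j)$ \emph{converge} to $(Y,\rho,\nu,y)$ if they all embed isometrically in one complete separable space so that $x_j\to y$ and $\int\varphi\,d\mu_j\to\int\varphi\,d\nu$ for every bounded continuous $\varphi$ with bounded support. Base points lie in the support, and spaces with isomorphic supports are identified. This is convergence in the separable metric space $(\mathbb M_*,d_*)$ of \cite[\S4]{bate}; see also \cite{gms}. We always take $Y=\supp\nu$.

The set $\Tan(\mu,x)$ consists of the limits of $(X,d/r,\mu/\mu(B(x,r)),x)$ along sequences $r\to0$, and $\Tan_n(\mu,x)$ of the limits of
\[T_r(\mu,x):=(X,d/r,r^{-n}\mu,x).\]
If $\Theta^n_*(\mu,x)>0$, each element of $\Tan_n(\mu,x)$ belongs to $\Tan(\mu,x)$ after multiplying its measure by a constant. The converse holds if also $\Theta^{*n}(\mu,x)<\infty$.

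\begin{theorem}[\cite{kirchheim}, {\cite[Theorem 1.2]{bate}}]\label{necessary}
If $E$ is $n$-rectifiable with $\cH^n(E)<\infty$, then at almost every point of $E$ the lower density is positive and the only tangent is an $n$-dimensional normed space.
\end{theorem}

\begin{lemma}\label{compact}
Let $(X_j,d_j,\mu_j,x_j)$ have proper subsets $G_j\ni x_j$, and let $f_j\colon X_j\to\R^n$ be $1$-Lipschitz with $f_j(x_j)$ bounded. Suppose that $c>0$ and that, for each $R>0$,
\begin{enumerate}[label=(\alph*)]
\item for large $j$, $\mu_j(B(a,r))\ge cr^n$ for all $a\in G_j$ and $r\le R$;
\item $\mu_j(B(x_j,R))$ is bounded and $\mu_j(B(x_j,R)\setminus G_j)\to0$.
\end{enumerate}
Then a subsequence converges to some $(Y,\rho,\nu,y)$ with $Y$ proper and
\begin{equation}\label{lower}
\nu(B(a,r))\ge cr^n\qquad\text{for all }a\in Y,\ r>0.
\end{equation}
The embeddings can be chosen so that each point of $Y$ is a limit of points $a_j\in G_j$, and each bounded sequence $a_j\in G_j$ subconverges to a point of $Y$. Moreover, there is a $1$-Lipschitz $g\colon Y\to\R^n$ such that $f_j(a_j)\to g(a)$ whenever $a_j\to a\in Y$.
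\end{lemma}
\begin{proof}
By (a) and (b), the sets $G_j\cap B(x_j,R)$ are uniformly totally bounded for each $R$. By Gromov's compactness theorem, a subsequence of the $G_j$ embeds in a common space $Z$ and converges there to a proper set $Y$, in the local Hausdorff sense. Enlarge $Z$ by gluing in each $X_j$ along $G_j$. The measures $\mu_j\llcorner G_j$ are bounded and tight on bounded sets, so they subconverge to a measure $\nu$ on $Y$. By (b) so do the $\mu_j$, and (a) gives \eqref{lower}. Finally, extend the $f_j$ to $Z$ and apply the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{remark}\label{push}
Suppose also that Borel sets $K_j\subset G_j$ have the following properties, for each $R$ and all large $j$: they contain $G_j\cap B(x_j,R)$, and $K_j\cap f_j^{-1}(Q(0,R))$ lies within a bounded distance of $x_j$. Then $g$ is proper, $(f_j)_\#(\mu_j\llcorner K_j)\to g_\#\nu$ against compactly supported continuous functions, and
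\[\limsup_j\diam\big(K_j\cap f_j^{-1}(Q)\big)\le\diam g^{-1}(\overline Q)\]
for every cube $Q$.
\end{remark}

The next lemma is a form of Preiss's principle that tangents may be translated; compare \cite{preiss} and \cite[Proposition 5.5]{bate}.

\begin{lemma}\label{uniform}
Let $\mu$ be finite and let $P$ be a Borel set on which $\Theta^n_*(\mu,\cdot)>0$. Then $\mu$-a.e.\ $x_0\in P$ lies in a compact set $G\subset P$ such that, writing $\cT=\Tan_n(\mu,x_0)$:
\begin{enumerate}[label=\textbf{G\arabic*.},ref=\textbf{G\arabic*}]
\item\label{G1} there are $c,r_0>0$ with $\mu(B(x,r))\ge cr^n$ for all $x\in G$ and $r\le r_0$;
\item\label{G2} if $x_j\in G$, $x_j\to x_0$, $r_j\to0$ and $T_{r_j}(\mu,x_j)$ converges, then the limit is in $\cT$;
\item\label{G3} $\mu(B(x_0,r)\setminus G)/\mu(B(x_0,5r))\to0$ as $r\to0$.
\end{enumerate}
The family $\cT$ is closed. It is invariant under changes of base point and under the dilations $(\rho,\nu)\mapsto(\rho/s,\nu/s^n)$. Its elements are proper and satisfy \eqref{lower}.
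\end{lemma}
\begin{proof}
Let $(U_k)$ be a countable base of $\mathbb M_*$. Since $x\mapsto T_r(\mu,x)$ is continuous on $\supp\mu$, the sets
\[A_{k,m}=\{x\in\supp\mu: T_r(\mu,x)\notin U_k\text{ for all }r<1/m\}\]
are closed. Let $A_k=\bigcup_mA_{k,m}$. Given $\theta>0$, choose $m_k$ and a compact set $D_k$ disjoint from $A_k$ so that the complement of $A_{k,m_k}\cup D_k$ has measure less than $2^{-k}\theta$. There is then a compact set $G\subset P\cap\bigcap_{k\ge1}(A_{k,m_k}\cup D_k)$ that satisfies \ref{G1} and has $\mu(P\setminus G)<2\theta$.

Let $x_0\in G$ and suppose that a limit as in \ref{G2} is not in $\cT$. Then it lies in some $U_k$ with $x_0\in A_k$. As $x_0\notin D_k$, we have $x_j\in A_{k,m_k}$ for large $j$. This contradicts $T_{r_j}(\mu,x_j)\in U_k$. By Lemma \ref{covering}, \ref{G3} holds almost everywhere in $G$, and $\theta$ was arbitrary.

Closedness and dilation invariance follow from the definition of $\cT$. By \ref{G1} and \ref{G3}, Lemma \ref{compact} applies with $G_j=G$ to any convergent sequence $T_{r_j}(\mu,x_0)$. This gives properness and \eqref{lower}. It also shows that each point of a tangent is a limit of points of $G$, so \ref{G2} allows us to change the base point.
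\end{proof}

\subsection{Essential maps}

\begin{definition}[Sheet]
Let $Y$ be a proper metric space, $g\colon Y\to\R^n$ continuous and $Q$ a cube. A compact set $C\subset g^{-1}(Q)$ is \emph{essential over $Q$} if no continuous map $C\to\partial Q$ agrees with $g$ on $C\cap g^{-1}(\partial Q)$. It is a \emph{sheet} of $g$ over $Q$ if it is also relatively open in $g^{-1}(Q)$.
\end{definition}

\begin{lemma}\label{essential}
Let $C$ be a sheet of $g$ over $Q$.
\begin{enumerate}
\item $g(C)=Q$, and $C\cap g^{-1}(Q')$ is a sheet over $Q'$ for every cube $Q'\subset Q$.
\item If $C$ is a finite union of disjoint compact sets, one of them is a sheet over $Q$.
\end{enumerate}
Moreover, on any proper metric space of topological dimension at least $n$, some $1$-Lipschitz map to $\R^n$ has a sheet.
\end{lemma}
\begin{proof}
If $g(C)$ missed an interior point of $Q$, radial projection from that point would contradict essentiality. If $C\cap g^{-1}(Q')$ were inessential, we could redefine $g$ on it so as to miss the centre of $Q'$, and project in the same way. This proves (1). For (2), maps to $\partial Q$ on the separate pieces would combine to give one on $C$.

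Let $Y$ be proper with dimension at least $n$. By the sum theorem, so is some closed ball $C\subset Y$. By \cite[Theorem VI.4]{hw} and Tietze's theorem, there is a continuous $h\colon C\to Q(0,3)$ for which $C$ is essential. Choose a Lipschitz $g\colon C\to\R^n$ with $|g-h|<1$. We claim that $C'=g^{-1}(Q(0,1))$ is essential for $g$ over $Q(0,1)$. Otherwise there is a continuous $\tilde g\colon C\to\R^n\setminus\{0\}$ that equals $g$ where $|g|\ge1$. Put $t=\max\{|h|-2,0\}$. Then $k=(1-t)\tilde g+th$ never vanishes and equals $h$ where $|h|=3$, so $3k/|k|$ contradicts the choice of $h$.

Extend $g|_{C'}$ to a bounded Lipschitz map on $Y$ and add $\dist(\cdot,C')$ to its first coordinate. The preimage of $Q(0,1)$ is now compact and contains $C'$, so it is a sheet. It remains to rescale the target.
\end{proof}

\subsection{Quantitative metric differentiation}
For a map $\psi$ from $\R^n$ to a metric space and a cube $Q$, let
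\[\md(\psi,Q)=\ell(Q)^{-1}\inf_p\sup_{z,z'\in Q}\big|d(\psi(z),\psi(z'))-p(z-z')\big|,\]
where $p$ ranges over the seminorms on $\R^n$.

\begin{theorem}[Azzam--Schul {\cite[Theorem 1.1]{as}}]\label{AS}
Let $\psi$ be $L$-Lipschitz and $\delta>0$. The sum of $|Q|$ over all dyadic $Q\subset[0,1)^n$ with $\md(\psi,3Q)>\delta$ is bounded by a constant depending only on $n$, $L$ and $\delta$.
\end{theorem}

\section{Perforated Tangents of Metric Spaces}\label{perf}

In this section we relate perforation to sheets and give two conditions that exclude it. If $g$ is a chart at infinity on $(Y,\rho,y)$, then for some $L\ge1$,
\begin{equation}\label{colip}
\rho(a,b)\le L|g(a)-g(b)|+o(R)\qquad\text{for }a,b\in B(y,R).
\end{equation}
In particular $g$ is proper, and $g^{-1}(Q(0,R))\subset B(y,2LR)$ for large $R$.

\begin{lemma}\label{hole}
Let $g$ be a chart at infinity on $Y$, and suppose that $g^{-1}(Q)$ is not a sheet for some cube $Q$. Then $g$ agrees outside a compact set with a chart at infinity that is not surjective.
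\end{lemma}
\begin{proof}
There is a continuous $\tilde g\colon Y\to\R^n\setminus\inte Q$ that equals $g$ outside the compact set $g^{-1}(Q)$. Approximate $\tilde g-g$ to within $\ell(Q)/4$ by a compactly supported Lipschitz map $u$. Then $g+u$ satisfies \eqref{chart} and misses the centre of $Q$.
\end{proof}

Recall that an embedding $\phi\colon\R^n\to Y$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $|u-v|\le t|u-v'|$ implies $\rho(\phi(u),\phi(v))\le\eta(t)\rho(\phi(u),\phi(v'))$.

\begin{prop}\label{qs}
A proper metric space that contains a quasisymmetric copy of $\R^n$ is not perforated.
\end{prop}
\begin{proof}
Let $\phi$ be the embedding, $g$ a chart at infinity and $h=g\circ\phi$. For $u\in\R^n$ and $t\in[0,1]$ put $\Delta=\rho(\phi(u),\phi(-tu))$. Quasisymmetry gives $\rho(\phi(u),\phi(0))\le\eta(1)\Delta$, and it gives $\rho(\phi(u),\phi(0))\to\infty$ as $|u|\to\infty$. Both $\phi(u)$ and $\phi(-tu)$ lie within $(1+\eta(1))\Delta$ of $\phi(0)$. Hence, by \eqref{colip}, $|h(u)-h(-tu)|\to\infty$ as $|u|\to\infty$, uniformly in $t$.

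Fix $z\in\R^n$ and choose $R$ so that $|h(u)-h(-tu)|>|z-h(0)|$ whenever $|u|=R$ and $t\in[0,1]$. As maps $\partial Q(0,R)\to\R^n\setminus\{0\}$, $h-z$ is homotopic to $h-h(0)$, and hence to the odd map $h(u)-h(-u)$. By Borsuk's theorem, $h-z$ has a zero in $Q(0,R)$. So $g$ is surjective.
\end{proof}

\begin{prop}\label{acyclic}
Let $\mathcal F$ be a family of $(n-1)$-acyclic proper pointed spaces. Suppose that $\mathcal F$ is compact in the pointed Gromov--Hausdorff topology, and invariant under dilations and changes of base point. Then no element of $\mathcal F$ is perforated.
\end{prop}
\begin{proof}
A $k$-chain in $Y$ is a finite linear combination of $(k+1)$-tuples of points, over the given field. We use the usual augmented boundary operator. A chain is \emph{$\delta$-fine} if its tuples have diameter at most $\delta$. If a map $\alpha$ moves the vertices of a $\delta$-fine cycle $u$ by at most $\delta'$, then the prism construction shows that $u-\alpha u$ bounds a $(\delta+2\delta')$-fine chain on the vertices of $u$ and $\alpha u$.

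\emph{Step 1. For $k<n$ and $R\ge1$ there are $\delta\in(0,\frac12]$ and $R'\ge R$ such that, for all $(Y,y)\in\mathcal F$, each $\delta$-fine $k$-cycle in $B(y,R)$ bounds a $\frac12$-fine chain in $B(y,R')$.}

First fix $(Y,y)$. Let $K=B(y,R+1)$ and let $N$ be a finite $\frac1{16}$-net of $K$. For $\delta\le\frac18$, let $V_\delta$ be the image of the $\delta$-fine $k$-cycles of $K$ in the homology of the complex of $\frac14$-fine chains of $Y$. Moving cycles to $N$ shows that $V_\delta$ is finite dimensional. Hence $V_\delta$ equals a fixed space $V$ for all small $\delta$. If $V\ne0$, there is a linear functional on $k$-chains that kills the boundaries of $\frac14$-fine chains and is non-zero on $V$. It is an Alexander--Spanier cocycle. Since Alexander--Spanier and \v Cech cohomology agree \cite[Chapter 6]{spanier}, it coincides with a coboundary (a constant, if $k=0$) on all sufficiently small tuples in the compact set $K$. So it vanishes on $V_\delta$ for small $\delta$, a contradiction. Thus $V_\delta=0$ for some $\delta$.

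The cycles on $N$ that bound $\frac14$-fine chains form a finite dimensional space. By filling a basis, we find $R''$ such that each $\delta$-fine $k$-cycle in $K$ bounds a $\frac14$-fine chain in $B(y,R'')$. If $(Y',y')$ is close enough to $(Y,y)$, we can move a $\delta/2$-fine cycle from $B(y',R)$ to $K$, fill it, move the filling back and add a prism. This proves the claim in a neighbourhood of $(Y,y)$, with constants $\delta/2$ and $R''+1$. Compactness of $\mathcal F$ completes the step.

\emph{Step 2. For $k\le n$ there is $\Lambda_k$ with the following property. For $Y\in\mathcal F$ and $0<\delta\le r$, there is a chain map $\Sd$ from $r$-fine to $\delta$-fine chains, in degrees at most $k$, which is the identity on points and is such that $\Sd\tau$ lies within $\Lambda_kr$ of the first point of $\tau$.}

This is trivial for $k=0$. Assume it for some $k<n$, and let $\delta'$ and $R'$ be given by Step 1 for $R=\Lambda_k+1$. Take $\Sd$ from $1$-fine to $\delta'$-fine chains in degrees at most $k$. For a $(k+2)$-tuple $\tau$ of diameter at most $1$, use Step 1 to define $\Sd\tau$ as a $\frac12$-fine filling of $\Sd\partial\tau$ within $R'$ of the first point of $\tau$. This settles the case $r=1$, $\delta=\frac12$ in degree $k+1$. Dilating and composing such maps gives the general case, with $\Lambda_{k+1}=2R'$.

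\emph{Step 3.} Let $g$ be a chart at infinity on $Y\in\mathcal F$, and suppose that $z$ is not in the closed set $g(Y)$. Fix a small $\kappa>0$ and then a large $R$. Triangulate $Q=Q(z,R)$ with mesh at most $\kappa R$, order the vertices, and let $u$ be the fundamental chain. For each vertex $v$ choose $a(v)\in Y$ with $|g(a(v))-v|\le\kappa R$. By \eqref{colip}, $a$ sends simplices to tuples of diameter at most $r=4L\kappa R$. Take $\Sd$ from Step 2 with $\delta\operatorname{Lip}(g)<\dist(z,g(Y))$.

For a simplex $\tau$, let $\Phi(\tau)$ be the affine singular chain spanned by the images under $g$ of the tuples of $\Sd(a\tau)$. Then $\Phi$ is a chain map into $\R^n\setminus\{z\}$. Moreover $\Phi(\tau)$ lies in the $C\kappa R$-neighbourhood of $\tau$, where $C$ is independent of $\kappa$ and $R$. If $C\kappa<1$ and $\tau\subset\partial Q$, these convex neighbourhoods miss $z$. By the acyclic carrier theorem, $\partial u$ is homologous to $\partial\Phi(u)$, and so to zero, in $\R^n\setminus\{z\}$. This is absurd, since $\partial u$ generates $\widetilde H_{n-1}(\R^n\setminus\{z\})$.
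\end{proof}

\section{Sheets of Least Density}\label{sheets}

Let $\cT$ and $c$ be as in Lemma \ref{uniform}, and suppose that some element of $\cT$ has topological dimension at least $n$. Define
\begin{equation}\label{w}
w=\inf\frac{\nu(C)}{|Q|},
\end{equation}
where the infimum is over all $(Y,\rho,\nu,y)\in\cT$, all $1$-Lipschitz $g\colon Y\to\R^n$, all cubes $Q$ and all sheets $C$ of $g$ over $Q$. By Lemma \ref{essential}, $w<\infty$. Each such sheet satisfies
\begin{equation}\label{density}
g_\#(\nu\llcorner C)\ge w\,\cL^n\llcorner Q.
\end{equation}
Indeed, the inequality holds on subcubes of $Q$ by Lemma \ref{essential}, on relatively open sets by Vitali's theorem, and on Borel sets by outer regularity. Put
\[L_0=2(8^nw/c+1).\]

\begin{lemma}\label{split}
Let $(Y,\rho,\nu,y)\in\cT$, let $g\colon Y\to\R^n$ be $1$-Lipschitz, and let $Q$ be a cube of side $\ell$. Let $C$ be a sheet over $2Q$ that contains every point of $g^{-1}(2Q)$ within $\ell/4$ of $C$. If
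\[\nu(C)<w|2Q|+c(\ell/4)^n,\]
then $\diam(C\cap g^{-1}(Q))\le L_0\ell$.
\end{lemma}
\begin{proof}
Let $D=C\cap g^{-1}(\frac32Q)$, which is a sheet over $\frac32Q$. Balls of radius $\ell/4$ centred in $D$ are contained in $C$. So, by \eqref{lower}, a maximal subset of $D$ with mutual distances greater than $\ell/2$ has $N\le L_0/2$ points. Call two points of $D$ equivalent if they are joined by a finite sequence in $D$ with steps at most $\ell/2$. There are at most $N$ classes. They are compact, and each has diameter at most $\frac32(N-1)\ell+\ell\le L_0\ell$.

By Lemma \ref{essential}, some class $D_1$ is a sheet over $\frac32Q$. Suppose that $a\in C\cap g^{-1}(Q)$ lies in another class. Then $B(a,\ell/4)$ lies in $D$, and hence in the class of $a$. Using \eqref{lower} and \eqref{density},
\[\nu(C)\ge\nu(D_1)+\nu(C\setminus D)+\nu(B(a,\ell/4))\ge w|\tfrac32Q|+w|2Q\setminus\tfrac32Q|+c(\ell/4)^n.\]
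This contradicts the hypothesis, so $C\cap g^{-1}(Q)\subset D_1$.
\end{proof}

\begin{prop}\label{extremal}
There exist $(Y,\rho,\nu,y)\in\cT$ and a $1$-Lipschitz $g\colon Y\to\R^n$ with $g(y)=0$ such that
\[g_\#\nu=w\cL^n\qquad\text{and}\qquad\rho(a,b)\le L_0|g(a)-g(b)|\quad\text{for all }a,b\in Y.\]
Moreover, $w\ge2^{-n}c$.
\end{prop}
\begin{proof}
Let $k\ge1$ and take a sheet $C$ over a cube $Q$ with $\nu(C)/|Q|<w+k^{-1}(2k)^{-n}$. The compact set $C$ is at a positive distance $\gamma$ from the closed set $g^{-1}(Q)\setminus C$. Almost all of $Q$ is covered by disjoint subcubes of side less than $\gamma$, and the part of $C$ over one of them satisfies the same inequality. After dilating and translating, we obtain $(Y_k,\rho_k,\nu_k,y_k)\in\cT$, a $1$-Lipschitz $g_k$, and a sheet $C_k\ni y_k$ over $Q(0,k)$, such that $g_k(y_k)=0$,
\[\dist\big(C_k,g_k^{-1}(Q(0,k))\setminus C_k\big)>2k\qquad\text{and}\qquad\nu_k(C_k)\le w|Q(0,k)|+1/k.\]
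By \eqref{density}, $(g_k)_\#(\nu_k\llcorner C_k)-w\cL^n\llcorner Q(0,k)$ is a positive measure of mass at most $1/k$. Since $B(y_k,k)\subset C_k$, we have $\nu_k(B(y_k,R))\le w(2R)^n+1$ for $R\le k$. So Lemma \ref{compact}, with $G_k=Y_k$, gives a limit $(Y,\rho,\nu,y)\in\cT$ and a limit map $g$.

For each fixed cube $Q$ and large $k$, Lemma \ref{split} gives $\diam(C_k\cap g_k^{-1}(Q))\le L_0\ell(Q)$. This implies the stated bound on $\rho$. It also shows that Remark \ref{push} applies to the $C_k$, and so $g_\#\nu=w\cL^n$. Finally, $c\le\nu(B(y,1))\le w|Q(0,1)|=2^nw$.
\end{proof}

\section{Unperforated Tangents Imply Rectifiability}\label{results}

Theorems \ref{main} and \ref{measures} will follow from the next result.

\begin{theorem}\label{key}
Let $\mu$ be finite, let $P$ be a pure set on which $\Theta^n_*(\mu,\cdot)>0$, and let $x_0$, $G$ and $\cT$ be as in Lemma \ref{uniform}. Suppose that some element of $\cT$ has topological dimension at least $n$, and define $w$ by \eqref{w}. Then there are $(Y,\rho,\nu,y)\in\cT$ and a $1$-Lipschitz chart at infinity $g$ on $Y$ such that
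\begin{equation}\label{light}
\limsup_{R\to\infty}R^{-n}\nu\big(g^{-1}(\pm[0,R]^n)\big)\le\tfrac32w
\end{equation}
for both signs, and such that $g^{-1}(Q)$ is not a sheet for some cube $Q$. In particular, $Y$ is perforated.
\end{theorem}

We begin with the stopping time. Let $(Y_0,\rho_0,\nu_0,y_0)$ and $g_0$ be given by Proposition \ref{extremal}. Choose $r_j\to0$ so that $T_{r_j}(\mu,x_0)=(X,d_j,\mu_j,x_0)$ converges to this tangent, and embed the sequence as in Lemma \ref{compact} with $G_j=G$. Extending $g_0$ to the ambient space and restricting gives $1$-Lipschitz maps $f_j\colon(X,d_j)\to\R^n$ that converge to $g_0$. Let $B_j$ be the $d_j$-ball with centre $x_0$ and radius $4L_0+2$, and put
\begin{gather*}
K_j=G\cap B_j,\qquad A_j(V)=K_j\cap f_j^{-1}(V),\\
\sigma_j=(f_j)_\#(\mu_j\llcorner K_j),\qquad\beta_j=(f_j)_\#(\mu_j\llcorner(B_j\setminus G)).
\end{gather*}
Then $\sigma_j(\R^n)$ is bounded, and $\beta_j(\R^n)\to0$ by \ref{G3}. For large $j$, the set $A_j(Q(0,4))$ lies within $d_j$-distance $4L_0+1$ of $x_0$. Let $Q_0=[0,1)^n$. For each dyadic $Q\subset Q_0$, Proposition \ref{extremal} gives
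\begin{equation}\label{start}
\sigma_j(Q)\to w|Q|,\qquad\limsup_j\diam A_j(3Q)\le3L_0\ell(Q),
\end{equation}
where diameters are measured with $d_j$.

Set $\varepsilon=10^{-n}c$ and $L=4L_0$, and note that $\varepsilon\le w/2$. For a given $j$, we call a dyadic cube $Q$ \emph{heavy} if $\sigma_j(Q)>(w+\varepsilon)|Q|$. We call a dyadic $Q\subset Q_0$ \emph{good} if
\[Q\text{ is not heavy},\qquad A_j(Q)\ne\emptyset\qquad\text{and}\qquad\diam A_j(3Q)\le L\ell(Q).\]
Let $\cS_j$ be the family of maximal dyadic subcubes of $Q_0$ that are not good. By \eqref{start}, the largest side $\delta_j$ of a cube in $\cS_j$ tends to $0$. We discard finitely many $j$ so that $Q_0$ is always good. A dyadic subcube of $Q_0$ is \emph{free} if it is not contained in a cube of $\cS_j$. Free cubes are good, and their ancestors in $Q_0$ are free. For $a\in A_j(Q_0)$, let $t_j(a)$ be the infimum of the sides of the free cubes that contain $f_j(a)$.

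\begin{lemma}\label{cover}
For all $a,b\in A_j(Q_0)$,
\begin{equation}\label{dist}
d_j(a,b)\le2L\big(|f_j(a)-f_j(b)|+t_j(a)\big).
\end{equation}
Moreover, the cubes of $\cS_j$ cover almost all of $Q_0$.
\end{lemma}
\begin{proof}
Let $Q\ni f_j(a)$ be free, and let $Q'\supset Q$ be the smallest dyadic cube with $\ell(Q')\ge|f_j(a)-f_j(b)|$. Then $Q'$ is good and $a,b\in A_j(3Q')$. Since $\ell(Q')\le\max\{\ell(Q),2|f_j(a)-f_j(b)|\}$, we obtain \eqref{dist}.

Let $F=Q_0\setminus\bigcup\cS_j$ and $\Sigma=A_j(F)$. Every dyadic subcube of $Q_0$ that meets $F$ is free. As $K_j$ is compact, it follows that $f_j(\Sigma)=F$. Also $t_j=0$ on $\Sigma$, so $f_j\colon\Sigma\to F$ is bi-Lipschitz by \eqref{dist}. No free cube is heavy, so $\sigma_j\llcorner F\le(w+\varepsilon)\cL^n$. Therefore $\mu\llcorner\Sigma$ is $n$-rectifiable, and $\mu(\Sigma)=0$ because $P$ is pure. By \ref{G1} and Lemma \ref{covering}, $\cH^n(\Sigma)=0$, and so $|F|=0$.
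\end{proof}

We next blow up at a typical stopping cube. Given $Q_j\in\cS_j$, we divide all distances in $(X,d_j)$ and $\R^n$ by $\ell(Q_j)$, divide all measures by $\ell(Q_j)^n$, and translate so that $Q_j$ becomes $I=[0,1)^n$. A hat denotes the result of this rescaling.

\begin{lemma}\label{blowup}
Let $\cI_j\subset\cS_j$ satisfy $\limsup_j|\bigcup\cI_j|>0$. Then, along a subsequence, there are $Q_j\in\cI_j$ and $x_j\in G$ such that $(X,\hat d_j,\hat\mu_j,x_j)$ and $\hat f_j$ converge, as in Lemma \ref{compact}, to some $(Y,\rho,\nu,y)\in\cT$ and some $1$-Lipschitz chart at infinity $g$ satisfying \eqref{light}. The conclusions of Remark \ref{push} hold for the sets $K_j$.
\end{lemma}
\begin{proof}
\emph{Step 1: choice of the cubes.} Define $\psi_j\colon\R^n\to\ell_\infty(K_j)$ by
\[\psi_j(z)(x)=\inf_{b\in A_j(Q_0)}\big\{d_j(x,b)+2L|z-f_j(b)|+2Lt_j(b)\big\}.\]
This map is $2L$-Lipschitz. For $a\in A_j(Q_0)$, \eqref{dist} gives
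\[d_j(x,a)\le\psi_j(f_j(a))(x)\le d_j(x,a)+2Lt_j(a).\]
Hence, for $a,b\in A_j(Q_0)$,
\begin{equation}\label{psi}
\big|\,\|\psi_j(f_j(a))-\psi_j(f_j(b))\|_\infty-d_j(a,b)\big|\le2L\max\{t_j(a),t_j(b)\}.
\end{equation}

Pass to a subsequence on which $|\bigcup\cI_j|\ge\theta>0$. We claim that there are constants $M,\kappa,M_1,M_2,\ldots>0$, numbers $\gamma_j\to0$, and points $z_j\in\bigcup\cI_j$ such that, for all large $j$:
\begin{enumerate}[label=\textbf{Z\arabic*.},ref=\textbf{Z\arabic*}]
\item\label{Z1} $\sigma_j(Q(z_j,r))\le Mr^n$ and $\beta_j(Q(z_j,r))\le\gamma_jr^n$ for all $r>0$;
\item\label{Z2} $\dist(z_j,\partial Q)\ge\kappa\ell(Q)$ for all $Q\in\cS_j\cup\{Q_0\}$;
\item\label{Z3} for each $i\ge1$, at most $M_i$ cubes $Q\in\cS_j$ satisfy $z_j\in2^iQ$;
\item\label{Z4} for each $i\ge1$, at most $M_i$ dyadic cubes $Q$ with $z_j\in Q\subset Q_0$ satisfy $\md(\psi_j,3Q)>1/i$.
\end{enumerate}
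It is enough to arrange that each condition fails on a subset of $Q_0$ of measure less than $\theta/4$. For \ref{Z1}, use the weak type maximal inequality, with $\gamma_j=\beta_j(\R^n)^{1/2}+1/j$. For \ref{Z2}, use $\sum_{\cS_j}|Q|\le1$. The counting functions in \ref{Z3} and \ref{Z4} have integrals bounded independently of $j$, by $2^{in}$ and by Theorem \ref{AS} respectively. So Chebyshev's inequality applies, with $M_i$ growing quickly. Let $Q_j$ be the cube of $\cI_j$ that contains $z_j$.

\emph{Step 2: the nearby stopping cubes are small.} Since $\delta_j\to0$, \ref{Z2} shows that $\hat Q_0$ contains any given bounded set for large $j$. For an integer $R\ge1$, let $s_j(R)$ be the largest side of a cube of $\hat\cS_j$ that meets $Q(0,R)$. It is a power of $2$, and by \ref{Z2} it lies between $1$ and $\max\{1,(R+1)/\kappa\}$. After passing to a subsequence, $s_j(R)$ equals some $s(R)$ for all large $j$, for each $R$. We claim that
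\begin{equation}\label{sublinear}
s(R)=o(R).
\end{equation}
Otherwise there are $i\ge2$ and $R_m\to\infty$ such that the numbers $s(R_m)$ are distinct and $s(R_m)\ge2^{3-i}R_m$. A cube $Q$ of side $s(R_m)$ that meets $Q(0,R_m)$ has $\hat z_j\in2^iQ$. For large $j$ this gives more than $M_i$ cubes in \ref{Z3}, a contradiction.

Fix $R$ and let $j$ be large. Every rescaled dyadic cube of side $2s(R)$ that meets $Q(0,R)$ is free. Therefore:
\begin{enumerate}[label=(\roman*)]
\item $\hat t_j\le2s(R)$ on $\hat A_j(Q(0,R))$;
\item each point of $Q(0,R)$ is within $2s(R)$ of $\hat f_j(K_j)$;
\item $\hat\sigma_j(Q)\le(w+\varepsilon)(\ell(Q)+4s(R))^n$ for each cube $Q\subset Q(0,R)$.
\end{enumerate}

\emph{Step 3: the limit.} The parent of $Q_j$ is good, so there is $x_j\in K_j$ that $f_j$ maps into it. Thus $|\hat f_j(x_j)|\le2$, and $x_j\to x_0$ in $X$. For fixed $R$ and large $j$, the $\hat d_j$-ball $B(x_j,R)$ lies in $B_j$, and $\hat f_j$ maps it into $Q(\hat z_j,R+3)$. By \ref{Z1}, its $\hat\mu_j$-measure is bounded and the measure of its part outside $G$ tends to $0$. So Lemma \ref{compact} applies with $G_j=G$, and by \ref{G2} the limit $(Y,\rho,\nu,y)$ is in $\cT$. By (i) and \eqref{dist}, Remark \ref{push} applies to the $K_j$. In view of \eqref{sublinear}, (ii) gives the second condition in \eqref{chart}, and (iii) gives \eqref{light}.

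\emph{Step 4: the norms.} Let $Q_j^k$ be the ancestor of $Q_j$ of side $2^k\ell(Q_j)$. After passing to a subsequence, $\md(\psi_j,3Q_j^k)$ converges to some $\alpha_k\le2L$ for each $k$. By \ref{Z4}, $\alpha_k\to0$. Choose seminorms $p_{j,k}$ that attain $\md(\psi_j,3Q_j^k)$ to within $1/j$. Since $\psi_j$ is $2L$-Lipschitz, they are bounded by a fixed multiple of $|\cdot|$. We may therefore assume that $p_{j,k}\to p_k$. The cube $3\hat Q_j^k$ contains $Q(0,2^k)$. So \eqref{psi} and (i) give
\[|\rho(a,b)-p_k(g(a)-g(b))|\le3\alpha_k2^k+4Ls(2^k)=o(2^k)\]
whenever $|g(a)|,|g(b)|<2^k$.

If $|v|=2^{k-1}$, choose $a,b\in Y$ with $g(a)$ and $g(b)$ within $o(2^k)$ of $v$ and $0$. As $g$ is $1$-Lipschitz, we obtain $p_k(v)\ge|v|-o(2^k)$. Hence $p_k\ge\frac12|\cdot|$ for large $k$. Finally, $g(B(y,R))\subset Q(0,R+2)$. So the first condition in \eqref{chart} holds with $\|\cdot\|_R=p_k$, where $k$ is least with $2^k>R+2$.
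\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Suppose that the conclusion fails. Then for every limit given by Lemma \ref{blowup}, $g^{-1}(Q)$ is a sheet for every cube $Q$. By \eqref{density}, this implies
\begin{equation}\label{nodeficit}
g_\#\nu\ge w\cL^n.
\end{equation}
Let $\eta=60^{-n}\varepsilon$. Call $Q\in\cS_j$ \emph{regular} if
\begin{enumerate}[label=\textbf{R\arabic*.},ref=\textbf{R\arabic*}]
\item\label{R1} $\sigma_j(Q)\ge(w-\eta)|Q|$;
\item\label{R2} $7Q$ contains a heavy dyadic cube of side $\ell(Q)$.
\end{enumerate}
Let $\cI_j$ consist of the cubes of $\cS_j$ that are not regular, and $\mathcal E_j$ of those that are regular and heavy.

We first show that $|\bigcup\cI_j|\to0$. If not, apply Lemma \ref{blowup}. By \eqref{nodeficit}, $\liminf_j\hat\sigma_j(I)\ge g_\#\nu(\inte I)\ge w$. So for large $j$, $Q_j$ satisfies \ref{R1} and must fail \ref{R2}. Then $g_\#\nu(\inte7I)\le7^n(w+\varepsilon)$, and \eqref{nodeficit} yields
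\[g_\#\nu(\overline{6I})\le6^nw+7^n\varepsilon<6^nw+c(3/4)^n.\]
Lemma \ref{split}, applied to the sheet $g^{-1}(\overline{6I})$, gives $\diam g^{-1}(\overline{3I})\le3L_0<L$. By Remark \ref{push}, $\diam A_j(3Q_j)\le L\ell(Q_j)$ for large $j$. Also $A_j(Q_j)\ne\emptyset$ by \ref{R1}, and $Q_j$ is not heavy because \ref{R2} fails. Thus $Q_j$ is good, contradicting $Q_j\in\cS_j$.

By \eqref{start}, Lemma \ref{cover} and \ref{R1},
\[w+o(1)=\sigma_j(Q_0)\ge(w-\eta)\Big(1-\big|\textstyle\bigcup\cI_j\big|\Big)+\varepsilon\big|\textstyle\bigcup\mathcal E_j\big|.\]
Therefore
\begin{equation}\label{few}
\limsup_j\big|\textstyle\bigcup(\cI_j\cup\mathcal E_j)\big|\le\eta/\varepsilon=60^{-n}.
\end{equation}

Now let $j$ be large and let $J_0\in\cS_j$ meet $\frac12Q_0$. We construct cubes $J_1,J_2,\ldots\in\cS_j$, stopping as soon as $J_i\in\cI_j\cup\mathcal E_j$. If $J_i$ is not in this family, \ref{R2} gives a heavy dyadic cube $Q\subset7J_i$ of side $\ell(J_i)$. Provided that $Q\subset Q_0$, it lies in some $J_{i+1}\in\cS_j$. Either $\ell(J_{i+1})\ge2\ell(J_i)$, or $J_{i+1}=Q$ is heavy and the construction stops.

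The centres of $J_i$ and $J_{i+1}$ are at most $4\ell(J_{i+1})$ apart. Hence those of $J_0$ and $J_m$ are at most $12\ell(J_m)\le12\delta_j$ apart. In particular, the proviso $Q\subset Q_0$ always holds. Since sides cannot double indefinitely, the construction ends at some $J_m\in\cI_j\cup\mathcal E_j$, and $J_0\subset27J_m$. By Lemma \ref{cover}, the cubes $27J$ with $J\in\cI_j\cup\mathcal E_j$ therefore cover almost all of $\frac12Q_0$. Now \eqref{few} gives $2^{-n}\le(27/60)^n$, which is false.

The last assertion of the theorem follows from Lemma \ref{hole}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measures}]
If $\mu\llcorner S$ is not $n$-rectifiable, then $S$ contains a pure set $P$ of positive measure on which the lower density is positive. By Lemma \ref{uniform} and Theorem \ref{key}, $\Tan_n(\mu,x)$ has a perforated element for almost every $x\in P$. This contradicts the hypothesis.
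\end{proof}

Recall that $\mu$ is \emph{asymptotically doubling} if $\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))$ is finite almost everywhere.

\begin{corollary}\label{doubling}
Let $\mu$ be finite and asymptotically doubling. Suppose that one of the following holds for $\mu$-a.e.\ $x$:
\begin{enumerate}[label=(\alph*)]
\item every element of $\Tan(\mu,x)$ contains a quasisymmetric copy of $\R^n$;
\item $n=1$ and every element of $\Tan(\mu,x)$ is connected or contains a closed subset homeomorphic to $\R$.
\end{enumerate}
Then the restriction of $\mu$ to $\{x:0<\Theta^n_*(\mu,x)<\infty\}$ is $n$-rectifiable.
\end{corollary}
\begin{proof}
Otherwise this set contains a pure set of positive measure. Choose $x_0$ in it as in Lemma \ref{uniform}, so that the hypotheses hold at $x_0$. There are $r_j\to0$ such that $r_j^{-n}\mu(B(x_0,r_j))$ is bounded. By doubling, so is $r_j^{-n}\mu(B(x_0,Rr_j))$ for each $R$. Thus $\cT\ne\emptyset$ by \ref{G1}, \ref{G3} and Lemma \ref{compact}. The elements of $\cT$ are unbounded by \eqref{lower}, so in either case they have topological dimension at least $n$. Let $Y$ and $g$ be given by Theorem \ref{key}. In case (a), Proposition \ref{qs} gives a contradiction.

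In case (b), let $g'$ be the non-surjective chart given by Lemma \ref{hole}. Its image is unbounded in both directions, so $Y$ is not connected. Hence there is a proper embedding $\gamma\colon\R\to Y$. The function $g\circ\gamma$ is proper, and it has the same limit at both ends, since otherwise $g'\circ\gamma$ would be surjective. Replacing $g$ by $-g$ if necessary, we take this limit to be $+\infty$. Let $\Gamma_1=\gamma((-\infty,-1])$, $\Gamma_2=\gamma([1,\infty))$ and $t_0=\max\{0,g(\gamma(-1)),g(\gamma(1))\}$.

Let $t>t_0$ be a point at which $g_\#\nu$ has a finite derivative, and let $J=[t-s,t+s]$ with $s$ small. Then $\nu(g^{-1}(2J))=O(s)$. By \eqref{lower}, the $s$-separated subsets of $g^{-1}(J)$ have cardinality bounded independently of $s$. As in Lemma \ref{split}, $g^{-1}(J)$ is therefore a finite union of disjoint compact sets of diameter $O(s)$. The rays $\Gamma_1$ and $\Gamma_2$ are closed and disjoint, and $g$ is proper, so for small $s$ none of these sets meets both rays. Each ray contains an arc that $g$ maps onto $J$, and the set containing such an arc is a sheet over $J$. Hence $g_\#\nu(J)\ge2w|J|$.

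The derivative of $g_\#\nu$ is thus at least $2w$ almost everywhere on $(t_0,\infty)$. So $g_\#\nu([0,R])\ge2w(R-t_0)$, which contradicts \eqref{light} because $w>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{necessary} and Proposition \ref{qs}, (1) implies all of the other conditions.

For the converse, let $\mu=\cH^n\llcorner E$. Under any of (2)--(5), $0<\Theta^n_*(\mu,x)\le\Theta^{*n}(\mu,x)\le1$ almost everywhere. So $\mu$ is asymptotically doubling, and $\Tan$ and $\Tan_n$ have the same underlying spaces. Thus (2) implies (1) by Theorem \ref{measures}, and each of (3) and (5) implies (1) by Corollary \ref{doubling}.

Finally assume (4), and let $x_0$ be a typical point as in Lemma \ref{uniform}. The upper density bound gives $\nu(B(y,R))\le(2R)^n$ for all elements of $\cT$. By Lemma \ref{compact}, and since $\cT$ is closed, the underlying pointed spaces form a compact family. Proposition \ref{acyclic} now gives (2).
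\end{proof}

\section{Unrectifiable Carpets}\label{carpets}

We prove Theorem \ref{examples}. Both spaces are built on the non-self-similar Sierpi\'nski carpets whose tangents were studied by Mackay, Tyson and Wildrick \cite{mtw}. The volume lost to the holes is restored in the first by changing the metric, and in the second by duplicating regions in the manner of Laakso \cite{laakso}.

Let $1/a_j\ge3$ be odd integers with $a_j\to0$ and $\sum a_j^n=\infty$, and let $q_j$ be positive integers. Put $s_0=1$, $h_j=a_js_{j-1}$ and $s_j=h_j/q_j$. The cube $[0,1]^n$ \emph{survives} at level $0$. From each surviving cube of level $j-1$ remove the concentric open cube of side $h_j$, a \emph{hole} of generation $j$. Divide the remainder into closed cubes of side $s_j$, which survive at level $j$. Let $S$ be $[0,1]^n$ with all holes removed. We need two facts.

\begin{enumerate}[label=\textbf{C\arabic*.},ref=\textbf{C\arabic*}]
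\item\label{C1} If $z\in S$ and $s_j\le t<s_{j-1}$, then $Q(z,t)$ meets at most $(4t/s_j)^n$ surviving cubes of level $j$ and contains at least $(t/3s_j)^n$ of them.
\item\label{C2} If $z\in S\cap(0,1)^n$ and $t_l\to0$, then any local Hausdorff limit of $(S-z)/t_l$ has the form $\R^n\setminus H$. Here $H$ is empty or is the interior of a limit of rescaled holes.
\end{enumerate}

For \ref{C1}, a surviving cube of level $j-1$ without its hole is a union of slabs of thickness at least $s_{j-1}/3$. One such slab contains $z$, and it contains a block of $\lceil t/3s_j\rceil^n$ cubes of level $j$ that includes $z$. For \ref{C2}, boundaries of holes lie in $S$, so holes of side $o(t_l)$ disappear in the limit. Distinct holes of generations $i\le j$ are at least $s_{j-1}/3$ apart, and $s_{j-1}/h_j\to\infty$, so at most one hole remains.

In an Ahlfors regular space, the tangents are the pointed Gromov--Hausdorff tangents, by Lemma \ref{compact}. They agree with those of a subset at its density points. By Theorem \ref{necessary}, such a space is purely unrectifiable if, at almost every point, some tangent is not homeomorphic to $\R^n$.

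\begin{proof}[Proof of Theorem \ref{examples}(a)]
Take $q_j=1$ and let $p_j=\prod_{i\le j}(1-a_i^n)$. Let $\omega$ be the increasing piecewise linear function with $\omega(0)=0$, $\omega(s_j)=s_jp_j^{-1/n}$, and $\omega(t)=t$ for $t\ge1$. On $[s_j,s_{j-1}]$ the ratio $\omega(t)/t$ decreases from $p_j^{-1/n}$ to $p_{j-1}^{-1/n}$. Hence $\omega$ is subadditive, and $d(z,z')=\omega(|z-z'|)$ is a metric on $S$. Since $p_j/p_{j-1}\to1$, we have $\omega(\lambda t)/\omega(t)\to\lambda$ as $t\to0$, locally uniformly in $\lambda\ge0$.

Choosing successive surviving cubes uniformly at random defines a probability measure on $S$. Each cube of level $j$ is chosen with probability $s_j^n/p_j$. By \ref{C1}, the measure of $Q(z,t)$ is comparable to $\omega(t)^n$, so $(S,d)$ is Ahlfors $n$-regular. Its tangents at points of $(0,1)^n$ are the limits in \ref{C2}.

The events that the cube chosen at level $j$ touches a hole of generation $j$ are independent, and have probability at least $a_j^n$. By the Borel--Cantelli lemma, infinitely many of them occur almost surely. So at almost every point, some tangent is the complement of an open cube.
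\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}(b)]
Fix an integer $b$ with $(b+2)^n+2\le2b^n$, and take $q_j=b2^{k_j}$ with $k_j\to\infty$. Near a hole of generation $j$, use coordinates in which the hole is $(0,b)^n$. Cubes of level $j$ then have side $2^{-k_j}$. Consider the \emph{collar} $[-1,b+1]^n\setminus(0,b)^n$ and the \emph{finger}
\[\bigcup_{i=0}^{k_j}\,[b+2+i,\,b+3+i]\times[0,2^{-i}]^{n-1}.\]
Since $n\ge2$, their total volume is at most $b^n$. Add cubes of level $j$ from $[-b-2,-2]\times[0,b]^{n-1}$ until the total volume is exactly $b^n$. Let $D_j$ be the interior of the union of these sets over all holes of generation $j$. We take the $a_j$ small, and let $k_j$ grow slowly, so that $D_j$ lies in the concentric halves of the cubes of level $j-1$.

Put $\phi_j=\dist(\cdot,\R^n\setminus D_j)$, and equip
\[X=\big\{(z,e_1\phi_1(z),e_2\phi_2(z),\ldots):z\in S,\ e_j\in\{0,1\}\big\}\]
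with the supremum metric. This space is compact. A \emph{cell} of level $j$ is a surviving cube of level $j$, together with a choice of $e_i$ for each $i\le j$ such that the cube lies in $\overline{D_i}$. The points of $X$ belonging to a cell form a set of diameter at most $s_j$. Each cell of level $j-1$ has exactly $(s_{j-1}/s_j)^n$ children, because the duplicated volume equals the volume of the hole. Choosing successive cells uniformly at random defines a measure on $X$, and each cell of level $j$ is chosen with probability $s_j^n$.

Let $x\in X$ lie over $z$, and let $s_j\le t<s_{j-1}$. Keeping the $e_i$ of $x$ fixed and using \ref{C1}, we see that $B(x,t)$ has measure at least $(t/3)^n$. If two cells of level $j$ over the same cube meet $B(x,t)$ and differ in $e_i$, then $\dist(z,\partial D_i)\le3t$. For $i<i'$ we have $\dist(\partial D_i,\partial D_{i'})\ge s_{i'-1}/4$. So if this occurs for both $i$ and $i'$, then $s_{i'-1}<24s_{j-1}$, which forces $i'\ge j-2$. It therefore occurs for at most four indices, and $B(x,t)$ has measure at most $16(4t)^n$. Thus $X$ is Ahlfors $n$-regular.

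Suppose that $z\in(0,1)^n$, and let $Y$ be a tangent at $x$ along scales $t_l$. After passing to a subsequence, let $H$ be as in \ref{C2}. Each $\phi_i$ is $1$-Lipschitz, so fixing all the $e_i$ gives an isometric copy of $S$ through $x$. If $H=\emptyset$, it follows that $Y$ contains an isometric copy of $\R^n$.

Otherwise $H$ comes from holes of generations $i=i(l)\to\infty$. Fixing every choice except $e_i$ gives an isometric copy of $\{(z',e\phi_i(z')):z'\in S,\ e\in\{0,1\}\}$ through $x$. If $H$ is bounded, the rescaled fingers converge to an infinite finger $W\subset\R^n\setminus H$. If $H$ is unbounded, the rescaled collars converge to $W=\R^n\setminus H$. In both cases $W$ is closed and homeomorphic to a closed half-space, and $Y$ contains a closed copy of
\[\{(z',e\dist(z',\partial W)):z'\in W,\ e\in\{0,1\}\}.\]
This is the double of $W$, which is homeomorphic to $\R^n$.

Finally, the events that the cell chosen at level $j$ lies over a collar of generation $j$ are independent, with probabilities comparable to $a_j^n$. Hence at almost every point there is a tangent for which $H$ is bounded and non-empty. This tangent has a proper closed subset homeomorphic to $\R^n$. By invariance of domain, it is not itself homeomorphic to $\R^n$.
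\end{proof}

\end{document}
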